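\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremann}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RG}{R\Gamma}
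\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\AB}{\mathrm{AB}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title[Cohomology of reductive $p$-adic groups]{An Atiyah--Bott formula for the mod $p$ cohomology of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moore and Matsumoto showed that the second continuous cohomology of a split simply connected group over a $p$-adic field $F$ is given by the Hilbert symbol. We determine the mod $p$ cohomology in all degrees, for split simple groups of every type, provided that $p$ is very good and $F$ contains the $p$-th roots of unity. The Betti numbers are those of the moduli stack of semistable bundles on a Riemann surface of genus $1+[F:\bQ_p]/2$. For arbitrary $F$ we obtain the answer in a range which grows linearly with $[F:\bQ_p]$. Both results rest on a computation of the mod $p$ cohomology of the stack of $G$-bundles on the Fargues--Fontaine curve.
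\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an extension of $\bQ_p$ of degree $d$ and $G$ a split connected reductive group over $F$. If $G$ is simple and simply connected, Moore \cite{Moore} and Matsumoto \cite{Matsumoto} proved that
\[
H^2(G(F),\Fp)=\Hom(\mu(F),\Fp),
\]
where cohomology is continuous and the classes come from the Hilbert symbol. This is the local input for Moore's form of the Hilbert Reciprocity Law. Braunling, Henrard and van Roosmalen \cite{BHR} asked what becomes of this law in other degrees and for non-commutative algebras, and they gave an answer in terms of $K$-theory. Matsukawa \cite{Matsukawa} has since shown that the local terms of their answer depend only on the center of the algebra in positive degrees. However, $K$-theory only sees the infinite general linear group, whereas Moore's theorem concerns a single group of any type. In this paper we extend the local theorem to all degrees without stabilizing.

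For a group or a stack $Y$, write $P(Y)=\sum_i\dim H^i(Y,\Fp)\,t^i$. Let $m_1,\dots,m_r$ be the exponents of the derived group $G_\der$ and put $h_i^j=\dim H^j(F,\Fp(-m_i))$. Define
\[
\AB_G=P(F^\times)^{\dim Z(G)}\prod_{i=1}^r\frac{(1+t^{2m_i+1})^{h_i^1}}{(1-t^{2m_i})^{h_i^0}(1-t^{2m_i+2})^{h_i^2}}.
\]
If $\mu_p\subset F$, then $(h_i^0,h_i^1,h_i^2)=(1,d+2,1)$ and $P(F^\times)=(1+t)^{d+2}/(1-t^2)$. In this case $\AB_G$ is the series which Atiyah and Bott \cite{AB} found for a Riemann surface with $2g=d+2$.

Fix a split maximal torus $T$ and a Borel subgroup containing it. The prime $p$ is \emph{pretty good} \cite{Herpel} if $X^*(T)/\bZ\Phi'$ and $X_*(T)/\bZ\Phi'^\vee$ have no $p$-torsion for every set of roots $\Phi'$. For a simple group this means that $p$ is very good: $p\nmid n+1$ in type $A_n$, $p>2$ in types $B,C,D$, $p>3$ in types $G_2,F_4,E_6,E_7$, and $p>5$ in type $E_8$. The condition passes to Levi subgroups. Every $\kappa\in\pi_1(G)$ determines an inner form $G_\kappa$, with $G_0=G$. If $G$ is adjoint, all inner forms arise in this way.

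\begin{theoremann}\label{thm_A}
Suppose that $\mu_p\subset F$ and that $p$ is pretty good for $G$.
\begin{enumerate}
\item Suppose $d=2g-2$ is even, which is automatic for odd $p$. For all $i$ and $\kappa$, the dimension of $H^i(G_\kappa(F),\Fp)$ is the $i$-th rational Betti number of the moduli stack of semistable $G$-bundles of degree $\kappa$ on a compact Riemann surface of genus $g$.
\item If $G$ is semisimple and simply connected, with simple roots $\Delta$, then
\[
P(G(F))=\sum_{I\subseteq\Delta}(-1)^{|\Delta\setminus I|}\,t^{d\dim N_I}\,\AB_{M_I}\prod_{\alpha\in\Delta\setminus I}\frac{t^{4\langle\rho^I,\alpha^\vee\rangle}}{1-t^{4\langle\rho^I,\alpha^\vee\rangle}}.
\]
Here $M_IN_I$ is the standard parabolic subgroup whose Levi factor has simple roots $I$, and $\rho^I$ is half the sum of the roots in $N_I$.
\end{enumerate}
\end{theoremann}

In particular, the answer depends only on the root datum, on $\kappa$ and on $d$. For the remaining results a weaker condition on $p$ suffices:
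\begin{equation}\tag{H}
\text{$H^*(G(\bC),\bZ)$ has no $p$-torsion, and no root is divisible by $p$ in $X^*(T)$.}
\end{equation}
Pretty good primes satisfy (H), see \cite{Steinberg}. Let $n_G$ be the least dimension of the unipotent radical of a proper parabolic subgroup; for example, $n_G=57$ in type $E_8$.

\begin{theoremann}\label{thm_B}
Let $F$ be arbitrary and assume \textup{(H)}. For every $\kappa$ and every $i\le d\,n_G$, the dimension of $H^i(G_\kappa(F),\Fp)$ is the coefficient of $t^i$ in $\AB_G$.
\end{theoremann}

Both theorems are proved in \S\ref{sect_Groups}. The classifying stack of $G_\kappa(F)$ is the semistable locus in a component $\Bun_G^\kappa$ of the stack of $G$-bundles on the Fargues--Fontaine curve \cite{FS}, and the main work is to compute the cohomology of the whole component.

\begin{theoremann}\label{thm_C}
Let $F$ be arbitrary and assume \textup{(H)}. Then $P(\Bun_G^\kappa)=\AB_G$ for every $\kappa$.
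\end{theoremann}

This will be shown in \S\ref{sect_Bun}. The plan comes from the theory over algebraic curves. We uniformize $\Bun_G$ by affine Grassmannians, as do Teleman \cite{Teleman} and Gaitsgory--Lurie \cite{GL}, using an analogue of Gaitsgory's contractibility theorem \cite{Gaitsgory}. We then remove the unstable strata by the Euler class argument of \cite{AB}.

The usual tools for carrying out this plan fail with $\Fp$-coefficients. Discs and spaces of sections of vector bundles are not acyclic, smooth base change is false, and there are no weights to make spectral sequences degenerate. We use two substitutes. A uniformizer of $F$ acts on the relevant spaces with contracting and expanding directions, and \S\ref{sect_Contract} proves a version of Braden's hyperbolic localization \cite{Braden} for such an action. Degeneration comes from the action of the $p$-torsion of $T(F)$.

With $\bQ_p$-coefficients the cohomology of $G(F)$ is classical \cite{CW}. The closest earlier work with $\Fp$-coefficients is that of Dotto and Le Hung \cite{DL}, who treat $G(\OO_F)$ and its Iwahori subgroups for $F$ unramified and $p$ large relative to the Coxeter number, and that of Kang and Salch \cite{KS} on Morava stabilizer groups at large primes. Both pass through Lie algebras and concern groups without $p$-torsion, whereas $G(F)$ in Theorem \ref{thm_A} contains $T[p]$. The use of $p$-adic geometry to compute group cohomology appears in \cite{BSSW,Coheight}.

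We determine only the additive structure. We do not treat torsion primes or outer forms, and for $\mu_p\not\subset F$ we say nothing beyond the range of Theorem \ref{thm_B}.

\section{Recollections on v-cohomology}

\textit{Conventions.} Let $C$ be the tilt of $\bC_p$. All v-stacks live over $*=\Spa C$. We write $\RG(Y)$ and $H^*(Y)$ for v-cohomology with coefficients in $\Fp$. For $Z\subset Y$ closed, $\RG_Z(Y)$ is the fiber of $\RG(Y)\to\RG(Y\setminus Z)$. Quotients by groups are stack quotients unless stated otherwise. A map is \emph{acyclic} if every base change of it induces an isomorphism on cohomology; this is v-local on the target. We write $X_S$ for the Fargues--Fontaine curve of $F$ over $S$, and $\infty$ for the divisor given by $\bC_p$. We regard $H^0(\mathcal F)$ and $H^1(\mathcal F)$, for a vector bundle $\mathcal F$ on the curve, as v-sheaves. Finally, $\pi$ is a uniformizer of $F$.

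We use three standard facts \cite[\S\S8, 14]{ECD}.
\begin{enumerate}
\item[(C1)] Cohomology satisfies v-descent. For a locally profinite group $J$, the groups $H^*(*/J)$ are its continuous cohomology groups.
\item[(C2)] Cohomology turns cofiltered limits of spatial diamonds into colimits. Thus, if $Y\to S$ is a map of spatial diamonds with $S$ strictly totally disconnected, then $H^i(Y)$ is the group of sections of a sheaf on $\pi_0S$ whose stalks are the cohomology groups of the geometric fibers.
\item[(C3)] For an affinoid perfectoid $\Spa(R,R^+)$ the cohomology is computed by the Artin--Schreier map $R\to R$, and so does not depend on $R^+$. Hence a quasi-compact injection of spatial diamonds whose image contains all rank one points is an isomorphism on cohomology.
\end{enumerate}

\begin{lemma}\label{lemma_Line}
Let $S^\sharp$ be an untilt of $S$ over $\bQ_p$. Then $\mathbb A^1_{S^\sharp}\to S$ is acyclic. The non-zero direct images of $\Fp$ along $\mathbb P^1_{S^\sharp}\to S$ are $\Fp$ in degree $0$ and $\Fp(-1)$ in degree $2$.
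\end{lemma}

\begin{proof}
We may take $S$ strictly totally disconnected. By (C2) the second claim reduces to the known case of an algebraically closed field. Over such a field a closed disc has no cohomology in degrees $\ge2$, and $H^1(\mu_p)$ consists of units modulo $p$-th powers. Every unit becomes a $p$-th power once the radius is multiplied by $|p|^3$. By (C2), the corresponding restriction map is zero in positive degrees over $S$ as well. Now exhaust the line by discs.
\end{proof}

An \emph{affine tower} of length $n$ is an $n$-fold iterated torsor under $\mathbb A^1_{\bC_p}$ over $*$. Affine towers are acyclic.

\begin{lemma}\label{lemma_Purity}
Let a $p$-adic Lie group $H$ act on an affine tower $W$ of length $n$. Let $Z\subset W/H$ be a closed substack which is an affine tower of length $n'$, and put $c=2(n-n')+\dim H$. Then
\[
\RG_{Z\times S}(W/H\times S)\cong\RG(S)[-c],
\]
naturally in $S$.
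\end{lemma}

\begin{proof}
We use Mann's six functors on solid almost $\OO^+/p$-modules with Frobenius, with unit $1$. The following are \cite[Theorems 1.2.4--1.2.8]{Mann} and \cite[\S1.3]{HM}. One has $R\Hom(1,1)=\RG$, and invertible objects are shifts of rank one $\Fp$-local systems. The affine line and $*/H$ are $p$-cohomologically smooth, with dualizing objects in degrees $-2$ and $-\dim H$. Dualizing objects of smooth maps are invertible and commute with base change.

So for the inclusion $i$ of $Z$ we have $i^!1=\omega_Z\otimes i^*\omega_{W/H}^{-1}=\bL[-c]$, and this persists after taking the product with $S$. The local system $\bL$ is trivial, as an affine tower has no non-trivial $\Fp^\times$-torsors. If $j$ is the open complement, then $j_!1\to1\to i_!1$ is a fiber sequence. This can be checked on totally disconnected spaces, where the closed part is an intersection of clopen subsets. Hence the left side is $R\Hom(1,i^!1)=\RG(Z\times S)[-c]$, and $Z$ is acyclic.
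\end{proof}

\begin{lemma}\label{lemma_Nilpotent}
Let a finite group $A$ act on a spatial diamond $Y$. If $\epsilon\in H^{>0}(A)$ restricts to zero on the stabilizer of every geometric point, then $\epsilon$ is nilpotent in $H^*(Y/A)$.
\end{lemma}

\begin{proof}
A class which is nilpotent on two open sets is nilpotent on their union. By quasi-compactness, (C2) and (C3), we may replace $Y$ by the orbit of a maximal point. By \cite[Proposition 21.9]{ECD} we then have $Y/A=\Spa(C')/\Pi$, with $C'$ algebraically closed and $\Pi$ a profinite group mapping to $A$. Its cohomology is $H^*(\Pi)$. As $C'$ has characteristic $p$, it has no non-trivial automorphism of finite order. So all elements of order $p$ in $\Pi$ map into the stabilizer of the geometric point. By compactness, the same holds in a sufficiently large finite quotient of $\Pi$. There $\epsilon$ vanishes on all elementary abelian $p$-subgroups, so it is nilpotent by Quillen's theorem \cite{Quillen}.
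\end{proof}

\section{Contracting automorphisms}\label{sect_Contract}

In this section all spaces are quasi-separated locally spatial diamonds with an automorphism $z$. We write $Y/z$ for the quotient by the action of $\bZ$.

\begin{definition}
We say that $z$ \emph{contracts} $V$ to a closed fixed point $0\in V(C)$ if there is a quasi-compact open $V_0$ with
\[
zV_0\subseteq V_0,\qquad\bigcap_k z^kV_0=\{0\},\qquad\bigcup_k z^kV_0=V.
\]
\end{definition}

For example, $\pi$ contracts $H^0(\mathcal F)$ for every vector bundle $\mathcal F$; see the proofs of \cite[II.2.16, II.2.17]{FS}. Choose a quasi-compact open $V'$ with $V_0\setminus zV_0\subseteq V'\subseteq V_0\setminus\{0\}$, and call it a \emph{collar}. Its translates cover $V\setminus\{0\}$ and only finitely many of them meet $V'$. Hence $(V\setminus\{0\})/z$ is spatial.

\begin{proposition}\label{prop_Hyperbolic}
Let $q\colon Y\to V$ be an equivariant map with an equivariant section $\sigma$. Suppose that
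\begin{enumerate}
\item $z^{-1}$ contracts $V$ to $0$,
\item $z$ contracts $U=q^{-1}(0)$ to $\sigma(0)$,
\item there is an open $Y_0\subseteq Y$ with $\bigcap_{m\ge0}z^mY_0=\sigma(V)$.
\end{enumerate}
Then $\sigma^*\colon\RG_{U/z}(Y/z)\to\RG_{0/z}(V/z)$ is an isomorphism. It remains one after taking the product with any v-stack $S$.
\end{proposition}

\begin{proof}
By descent we may take $S$ affinoid. It is then carried along as a factor, and we omit it. Recall that if a decreasing sequence of quasi-compact opens has its intersection inside an open set, then so does one of its members.

\textit{(Step 1)} Let $V_0$ and $U_0$ be as in the definition, and put $V_k=z^{-k}V_0$. We may assume $U_0\subseteq Y_0$. Choose a quasi-compact open $N\subseteq Y_0\cap q^{-1}V_0$ with $N\cap U=U_0$. The sets $z(N\cap q^{-1}V_k)$ shrink to $zU_0\subseteq N$, and the $V_k$ shrink to $0\in\sigma^{-1}N$. So after replacing $V_0$ by some $V_k$ and $N$ by $N\cap q^{-1}V_k$, we have
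\[
\sigma(V_0)\subseteq N\qquad\text{and}\qquad z(N\cap q^{-1}V_1)\subseteq N.
\]
The quasi-compact opens $N_m=z^m(N\cap q^{-1}V_m)$ therefore decrease, and by (3) their intersection is $\sigma(V_0)$. Since $z(N_m\cap q^{-1}V_1)=N_{m+1}$, they satisfy:
\begin{equation}\label{eq_Stay}
\text{if $y\in N_m$ and $q(zy)\in V_0$, then $zy\in N_m$.}
\end{equation}
Put $O_m=\bigcup_{k\in\bZ}z^kN_m$. This is an invariant open neighborhood of $U$, so $\RG_{U/z}(Y/z)=\RG_{U/z}(O_m/z)$ for every $m$. We compute the colimit over $m$.

\textit{(Step 2)} By \eqref{eq_Stay}, the set of $k$ with $z^ky\in N_m$ is an interval, for every $y$. Hence $O_m$ is glued from the translates of $N_m$ along consecutive overlaps, and
\[
\RG(O_m/z)=\fib\bigl(1-z^*\colon\RG(N_m)\to\RG(N_m\cap z^{-1}N_m)\bigr).
\]
The same formula with $V_0$ in place of $N_m$ computes $\RG(V/z)$. By (C2), $\varinjlim\RG(O_m/z)=\RG(V/z)$.

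\textit{(Step 3)} Let $V'\subseteq V_0$ be a collar, disjoint from $V_{k_0}$ say. By \eqref{eq_Stay}, the set $O_m\cap q^{-1}V'$ is covered by the $z^kN_m$ with $-k_0<k\le0$. So these sets are quasi-compact and shrink to $\sigma(V')$. Thus the $(O_m\setminus U)/z$ are spatial, with intersection $(V\setminus\{0\})/z$. Apply (C2) again and take fibers.
\end{proof}

The case $V=*$ reads as follows.

\begin{corollary}\label{cor_Contract}
If $z$ contracts $U$, then $S\times U/z\to S\times */\bZ$ is an isomorphism on cohomology for every $S$.
\end{corollary}

\section{The Harder--Narasimhan stratification}

We recall the geometry from \cite[Chapter III and \S V.3]{FS}. A point $b$ of $\Bun_G^\kappa$ is given by a standard parabolic subgroup $MN$ and a lift $\kappa_M\in\pi_1(M)$ of $\kappa$ whose slope $\nu\in X_*(Z(M))_\bQ$ is positive on the roots in $N$. The bundle $\EE_b$ is induced from the semistable $M$-bundle $\EE_M$ of degree $\kappa_M$. Put
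\[
J_b=\Aut(\EE_M)=M_{\kappa_M}(F)\qquad\text{and}\qquad c_b=2\langle2\rho,\nu\rangle+d\dim N.
\]
Only finitely many $b$ have $\langle2\rho,\nu\rangle$ below a given bound. If the points are listed by increasing $\langle2\rho,\nu\rangle$, every initial segment is open. The first stratum is $*/G_\kappa(F)$. We write $\RG_b$ and $H^*_b$ for cohomology with support in the locally closed stratum of $b$.

Let $V_b$ classify bundles under the opposite parabolic $MN^-$ together with an identification of the associated $M$-bundle with $\EE_M$. Let $0\in V_b$ be the split bundle. By \cite[V.3.5--V.3.7]{FS} the following hold.
\begin{itemize}
\item $V_b$ is an iterated torsor under the sheaves $H^1(\mathcal F)$, where $\mathcal F$ runs through the graded pieces of $\operatorname{Lie}N^-$ twisted by $\EE_M$.
\item The map $f\colon V_b/J_b\to\Bun_G$ is separated, representable in locally spatial diamonds and $\ell$-cohomologically smooth for $\ell\ne p$. In particular it is a v-cover of its open image. The preimage of $b$ is $0/J_b$.
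\item Suppose $M\ne G$, and let $z\in J_b$ be the value at $\pi$ of a positive integral multiple of $\nu$. Then $z$ is central and $z^{-1}$ contracts $V_b$.
\end{itemize}

\begin{proposition}\label{prop_Glue}
The map $f^*\colon\RG_b(\Bun_G)\to\RG_{0/J_b}(V_b/J_b)$ is an isomorphism.
\end{proposition}

\begin{proof}
We may assume $M\ne G$. By descent along $f$, it suffices to show that the diagonal of $V_b/J_b$ in its $(j+1)$-fold fiber product over $\Bun_G$ induces an isomorphism on cohomology with support over $b$. This fiber product is $Y/J_b$, where $Y$ classifies a point of $V_b$ and $j$ further parabolic reductions of the same type of its $G$-bundle. Let $q\colon Y\to V_b$ be the projection and $\sigma$ the diagonal. By descent along the $J_b/z^\bZ$-torsor $Y/z\to Y/J_b$, it suffices to obtain the conclusion of Proposition \ref{prop_Hyperbolic}.

Condition (1) holds. The fiber $U$ is $(\Aut(\EE_b)/J_b)^j$. By \cite[III.5.1]{FS} and the exponential map, this is $H^0$ of $j$ copies of the twist of $\operatorname{Lie}N$. So (2) holds. We arrange (3) on an \'etale neighborhood of $U$.

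Choose a dominant character $\chi$ of $T$ which is orthogonal to exactly those simple coroots which belong to $M$. Let $\EE$ be the vector bundle attached to our $G$-bundle and to the irreducible representation of highest weight $\chi$. A reduction to $MN^-$ gives a line bundle quotient of $\EE$, and is determined by it. For the reduction coming from $V_b$, this is a map $\phi_0\colon\EE\to\LL$ with $\LL=\chi(\EE_M)$. Its kernel has a filtration $0=\EE_0\subset\dots\subset\EE_n$ whose graded pieces $\mathcal F_i$ are the twists by $\EE_M$ of the lower weight spaces of $\nu$.

Let $\widetilde Y\to Y$ be the $(F^\times)^j$-torsor of identifications of the other $j$ line bundles with $\LL$. It carries a map $\phi\colon\EE\to\LL^j$. It has evident sections over $U$ and over $\sigma(V_b)$, which agree at $\sigma(0)$. We lift $z$ to $\widetilde Y$, normalized by the scalar $\chi(z)$ so that these sections are equivariant. Let $\widetilde Y^i$ be the closed locus where $\phi$ kills $\EE_i$. On $\widetilde Y^{i-1}$ we obtain a map
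\[
u_i\colon\widetilde Y^{i-1}\longrightarrow H^0(\mathcal F_i^\vee\otimes\LL)^j
\]
with zero locus $\widetilde Y^i$, and $z$ multiplies $u_i$ by a positive power of $\pi$. Choose quasi-compact open neighborhoods $\Omega_i$ of zero which are stable under $(\OO_F^\times)^j$. Let $\widetilde Y_0$ be the open set where $u_i\in\Omega_i$ whenever $u_i$ is defined. Induction on $i$ gives $\bigcap_mz^m\widetilde Y_0=\widetilde Y^n$, and this is the preimage of $\sigma(V_b)$.

Now replace $Y$ by the covering $\widetilde Y/(\OO_F^\times)^j$, with all sheets over $U\cup\sigma(V_b)$ removed except the chosen one. This space is \'etale over $Y$ and maps isomorphically over $U$, so cohomology with support in $U$ is unchanged. It satisfies (3).
\end{proof}

\begin{lemma}\label{lemma_Thom}
We have $\RG_{0\times S}(V_b\times S)\cong\RG(S)[-c_b]$, naturally in $S$.
\end{lemma}

\begin{proof}
Trivialize $\EE_M$ away from $\infty$, as in \cite[III.3.1]{FS}. Write $B_e$ for the functions on the complement of $\infty$, and $\xi$ for a uniformizer of $B_\dR^+$. Beauville--Laszlo gluing gives
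\[
V_b=N^-(B_e)\backslash N^-(B_\dR)/L,
\]
where $L$ is a conjugate of $N^-(B_\dR^+)$ under $M(B_\dR)$. With $N^-(B^+_\dR)$ in place of $L$ we would get the stack of $N^-$-torsors. That stack is $*/N^-(F)$, because $H^0(\OO)=F$ and $H^1(\OO)=0$. Choose $m$ such that the congruence subgroup $L_m\subseteq N^-(B_\dR^+)$ of level $\xi^m$ lies in $L$. Then
\[
N^-(B_e)\backslash N^-(B_\dR)/L_m=N^-(F)\backslash N^-(B_\dR^+/\xi^m)
\]
is the quotient of an affine tower of length $m\dim N$ by a Lie group of dimension $d\dim N$. It maps to $V_b$ by a v-locally trivial fibration with fiber $L/L_m$. The twist of $\operatorname{Lie}N^-$ has degree $-\langle2\rho,\nu\rangle$, so this fiber is an affine tower of length $m\dim N-\langle2\rho,\nu\rangle$. Hence the fibration is acyclic, and Lemma \ref{lemma_Purity} applies to its fiber over $0$.
\end{proof}

\begin{theorem}\label{thm_HN}
\leavevmode
\begin{enumerate}
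\item We have $H^i_b(\Bun_G)=0$ for $i<c_b$.
\item If $\mu_p\subset F$ and $p$ is pretty good, then
\[
P(\Bun_G^\kappa)=\sum_bt^{c_b}P(J_b),
\]
where $b$ runs through the points of $\Bun_G^\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop_Glue} and Lemma \ref{lemma_Thom}, there is a character $\omega\colon J_b\to\Fp^\times$ with
\[
H^*_b(\Bun_G)=H^{*-c_b}(J_b,\omega).
\]
This gives (1). Forgetting the support and restricting to $0/J_b$ is multiplication by an Euler class $e\in H^{c_b}(J_b,\omega^{-1})$. For (2) we show that $\omega$ is trivial and that $e$ is not a zero divisor. Then the long exact sequences for adding one stratum at a time break into short exact sequences, and the formula follows since $c_b\to\infty$.

\textit{(Step 1)} Assume $M\neq G$. Let $A$ be the $p$-torsion of $Z(M)^\circ(F)$, a central subgroup of $J_b$. Let $\Phi_M$ be the set of roots of $M$, and $\alpha$ any other root. Since $X^*(T)/\bZ(\Phi_M\cup\{\alpha\})$ has no $p$-torsion, the restriction of $\alpha$ to $Z(M)^\circ$ is not divisible by $p$. As $\mu_p\subset F$, it is non-trivial on $A$. So $A$ has no non-zero fixed vector in any of the $F$-vector spaces $H^1(\mathcal F)$ from which $V_b$ is built. Hence $A$ has no fixed geometric point on $V_b\setminus\{0\}$, nor on the spatial diamond $(V_b\setminus\{0\})/z$, since $\bZ$ is torsion-free and acts freely.

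Let $\epsilon\in H^*(A)$ be the product of the first Chern classes of all non-trivial characters. It is not a zero divisor and it vanishes on every proper subgroup. By Lemma \ref{lemma_Nilpotent}, a power of $\epsilon$ vanishes on $(V_b\setminus\{0\})/A$. This power lifts to cohomology with support in $0$, and so is a multiple of $e|_A$. Thus $e|_A$ is not a zero divisor in $H^*(A)$.

\textit{(Step 2)} We conclude as in \cite{AB,Duflot}. Pull back along the multiplication map $a\colon A\times J_b\to J_b$, and filter $H^*(A)\otimes H^*(J_b,-)$ by the degree of the first factor. The top component of $a^*e$ lies in $H^{c_b}(A)\otimes H^0(J_b,\omega^{-1})$ and equals $e|_A\ne0$. So $\omega$ is trivial. If $x\in H^*(J_b)$ is non-zero, then so is $a^*x$. The top component of $a^*(ex)$ is then $e|_A$ times that of $a^*x$, and is non-zero.
\end{proof}

\section{Divisors}

Let $\Div^k=(H^0(\OO(k))\setminus\{0\})/F^\times$ be the space of effective relative Cartier divisors of degree $k$. It is proper over $*$, and it is the sheaf quotient of $(\Div^1)^k$ by the symmetric group $\mathfrak S_k$; see \cite{Fargues} and \cite[\S\S II.1, II.3]{FS}. Let $\mathbb F_q$ be the residue field of $F$ and $\Gamma$ its absolute Galois group. Since $\Div^1=*\times_{\mathbb F_q}(\Spd F/\varphi)$, there is a map $\Div^1\to*/\Gamma$. The following form of Drinfeld's lemma is well known.

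\begin{lemma}\label{lemma_Drinfeld}
The map $\Div^1\to*/\Gamma$ is acyclic.
\end{lemma}

\begin{proof}
The corresponding $\Gamma$-torsor is the spatial diamond $*\times_{\mathbb F_q}(\Spa C/\varphi)$. By (C2) and (C3), we must show that $(S\times_{\mathbb F_q}\Spa C)/\varphi_C$ has the cohomology of a point when $S$ is a geometric point of rank one. The two partial Frobenius maps act by mutually inverse maps on cohomology, so we may divide by $\varphi_S$ instead. As $C$ is a completed algebraic closure of $\mathbb F_q((x))$, the quotient is then the limit of the curves $X_{S,E}$ attached to the finite separable extensions $E$ of $\mathbb F_q((x))$. We have $\RG(X_{S,E},\OO)=E$ by \cite[II.2.5]{FS}. So $\RG(X_{S,E})$ is the Artin--Schreier complex $E\to E$, and its colimit over $E$ is $\Fp$.
\end{proof}

Let $\bL$ be a one-dimensional $\Fp$-representation of $\Gamma$ and $h^j=\dim H^j(\Gamma,\bL)$. Stabilizers in $\mathfrak S_k$ act trivially on the fibers of $\bL^{\boxtimes k}$, so it descends to a local system $\bL^{(k)}$ on $\Div^k$. The next statement is the analogue of Macdonald's formula for symmetric powers of a surface.

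\begin{proposition}\label{prop_Div}
For every $S$ we have $\RG(S\times\Div^k,\bL^{(k)})=\RG(S)\otimes\RG(\Div^k,\bL^{(k)})$, and
\[
\sum_{i,k}\dim H^i(\Div^k,\bL^{(k)})\,t^iu^k=\frac{(1+ut)^{h^1}}{(1-u)^{h^0}(1-ut^2)^{h^2}}.
\]
\end{proposition}

\begin{proof}
For an $\mathfrak S_k$-set $E$, each component of the category of transitive $\mathfrak S_k$-sets over $E$ has a final object. So the orbit set of $E$ is the homotopy colimit of the fixed point sets $E^H$ over the orbit category. The same then holds for sheaves. Thus $\Div^k$ is the homotopy colimit of the powers $(\Div^1)^{H\backslash\{1,\dots,k\}}$.

By Lemma \ref{lemma_Drinfeld}, we may replace $\Div^1$ by $*/\Gamma$ in this diagram without changing the cohomology. Write $*/\Gamma$ as the realization of the simplicial profinite set $\Gamma^\bullet$. Realization commutes with finite products and with colimits, so the new colimit is the realization of the orbit sets $(\Gamma^\bullet)^k/\mathfrak S_k$. For affinoid $S$ we obtain
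\[
\RG(S\times\Div^k,\bL^{(k)})=\RG(S)\otimes\bigl((C^\bullet)^{\otimes k}\bigr)^{\mathfrak S_k},
\]
where $C^\bullet$ is the cosimplicial vector space of continuous cochains of $\Gamma$ with values in $\bL$.

We now argue as Dold does \cite{Dold}. Up to cosimplicial homotopy, $C^\bullet$ is a sum of $h^j$ copies of the reduced cochains of the $j$-sphere, for $j=0,1,2$. The functor $\bigoplus_k((-)^{\otimes k})^{\mathfrak S_k}$ preserves homotopies and turns sums into tensor products. On the three building blocks it has the series $1/(1-u)$, $1+ut$ and $1/(1-ut^2)$. Indeed, the positive symmetric powers of a circle are homotopy equivalent to a circle, and those of a $2$-sphere are complex projective spaces. This proves the formula. In particular the cohomology of $\Div^k$ is finite-dimensional, so the first claim extends to all $S$ by descent.
\end{proof}

\section{Meromorphic functions}

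Let $\KK$ be the v-sheaf of meromorphic functions on the curve. Its sections are locally fractions $s/s_0$ of sections of a line bundle, where $s_0$ is non-zero on every geometric fiber and so defines a relative Cartier divisor. A section of $\KK$ is invertible exactly if it is non-zero on every geometric fiber, and this is an open condition.

Let $h$ be a non-zero form over $F$ in $m+1$ variables which is divisible by the first variable. Let $\ZZ_k$ classify line bundles of degree $k$ with sections $s=(s_0,\dots,s_m)$ such that $h(s)$ is non-zero on every geometric fiber. Fix distinct points $x_1,x_2,\dots\in\Div^1(C)$, different from $\infty$. Let $\ZZ'_k\subseteq\ZZ_k$ be the open set where $h(s)$ is non-zero at one of $x_1,\dots,x_k$.

\begin{lemma}\label{lemma_Depth}
For every $S$, the map $S\times\ZZ'_k\to S\times\Pic^k$ is an isomorphism on $H^i$ for $i\le k-2$.
\end{lemma}

\begin{proof}
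We have $\Pic^k=*/F^\times$, and $\ZZ'_k$ is open in $H^0(\OO(k))^{m+1}/F^\times$. By Corollary \ref{cor_Contract} and descent along $F^\times/\pi^\bZ$, the latter stack has the same cohomology as $\Pic^k$, also after taking the product with $S$. It remains to show that cohomology with support in the complement of $\ZZ'_k$ vanishes in degrees $<k$.

Write $\OO(k)=\OO(x_1+\dots+x_k)$ and $B_i=H^0(\OO(x_i))^{m+1}$. This is a perfectoid open polydisc \cite[II.2.2]{FS}. The sum map $\bigoplus\OO(x_i)\to\OO(k)$ is surjective with kernel $\OO^{k-1}$. So $\prod B_i\to H^0(\OO(k))^{m+1}$ is a torsor under a locally profinite group. The value of $h(s)$ at $x_i$ depends only on the $i$-th factor. It is a non-zero function $g_i$ on the untilt of $B_i$ given by $x_i$. By descent, it suffices to prove the vanishing for $S\times\prod B_i$ with support in $S\times\prod\{g_i=0\}$, where $S$ is affinoid perfectoid. By the Artin--Schreier sequence we may take coefficients in $\OO$.

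Exhaust $B_i$ by closed polydiscs $B_{i,n}$, and let $B'_{i,n}\subseteq B_{i,n}$ be the rational subset where $|g_i|\ge|p|^n$. The complex in question is the derived limit over $n$ of
\[
\OO(S)\mathbin{\widehat\otimes}_C\widehat\bigotimes_{i=1}^k\bigl[\OO(B_{i,n})\longrightarrow\OO(B'_{i,n})\bigr].
\]
For large $n$ the set $B'_{i,n}$ is non-empty. By \cite[Corollary 6.7]{Perfectoid}, it is defined by a lower bound for the absolute value of one function on $B_{i,n}$ itself, so it contains the Gauss point. Each arrow is therefore an isometric embedding of Banach spaces of countable type, and hence splits. So the complex has cohomology only in degree $k$, and the derived limit has none below $k$.
\end{proof}

\begin{proposition}\label{prop_Acyclic}
For every split reductive group $G$, the map $G(\KK)\to*$ is acyclic.
\end{proposition}

\begin{proof}
Finitely many $G(F)$-translates of the big cell cover $G$, and their $\KK$-points cover $G(\KK)$. All their intersections are non-empty principal open subsets of affine space. So it suffices to treat $U(\KK)$, where $U\subseteq\mathbb A^m$ is the locus $h(1,-)\ne0$ for a form $h$ as above.

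The commutative monoid $\Div=\coprod\Div^k$ acts freely on the sheaf $\ZZ=\coprod\ZZ_k$ by $(\LL,s)\mapsto(\LL(D),s)$. The map $\ZZ\to U(\KK)$, $s\mapsto(s_i/s_0)$, is invariant and surjective. Two sections $(\LL,s)$ and $(\LL',s')$ with the same image have the common translate $(\LL\otimes\LL',ss'_0)$. So the fibers are directed sets under the action, and $U(\KK)$ is the homotopy quotient of $\ZZ$ by $\Div$. Let $\ZZ_\infty$ be the colimit of $\ZZ$ under repeated addition of $\infty$. Addition of $\infty$ induces the identity of $U(\KK)$, so $U(\KK)$ is also the homotopy quotient of $\ZZ_\infty$.

Addition of $\infty$ maps $\ZZ'_k$ into $\ZZ'_{k+1}$. Its iterates map $\ZZ_k$ into $\ZZ'_{k'}$ once $k'>k\deg h$, because $h(s)$ has only $k\deg h$ zeros. Thus Lemma \ref{lemma_Depth} shows that $S\times\ZZ_\infty\to S\times\Pic$ is an isomorphism on cohomology for every $S$. This includes the case $m=0$, where $\ZZ=\Div$ and $U(\KK)=*$. So the equivariant map $\ZZ_\infty\to\Div_\infty$ given by $s_0$ is an isomorphism on cohomology after taking the product with any $S$. Passing to bar constructions, the same holds for $U(\KK)\to*$.
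\end{proof}

\section{The cohomology of the stack of bundles}\label{sect_Bun}

Assume (H). Until the last step we also assume that $G_\der$ is simply connected.

\subsection{The affine Grassmannian}\label{subsect_Gr}

Let $Q$ be the coroot lattice and $K$ the compact form of $G_\der$. Let $R$ be the symmetric algebra on $X^*(T)/p$, with generators in degree $2$. By (H) the roots are non-zero in $R$, and we write $R_\loc$ for the ring obtained by inverting them.

Let $\mathsf H$ be the $T$-equivariant mod $p$ homology of the complex affine Grassmannian of $G_\der$. We recall its structure from \cite[Chapter XI]{Kumar} and \cite{YZ}. Localization to the fixed points makes $\mathsf H$ a subring of the group ring $R_\loc[Q]$. It has an $R$-basis consisting of one Bott--Samelson class for each Iwahori orbit $w$,
\begin{equation}\label{eq_BS}
[Z_w]=\sum_{v}\frac{e^{\lambda(v)}}{\mathrm{eu}(v)}.
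\end{equation}
Here $v$ runs through the $T$-fixed points of the Bott--Samelson variety $Z_w$, the element $\lambda(v)\in Q$ is its image, and $\mathrm{eu}(v)$ is the product of the tangent weights, which are roots. The reduction of $\mathsf H$ modulo $R^{>0}$ is the Pontryagin ring $H_*(\Omega K,\Fp)$. As $K$ has no $p$-torsion, this is a polynomial ring on generators of degrees $2m_1,\dots,2m_r$ \cite{Bott}. Fix homogeneous lifts of these generators,
\[
y_i=\sum_\lambda c_{i,\lambda}e^\lambda\in\mathsf H\qquad(c_{i,\lambda}\in R_\loc).
\]

For the rest of this subsection suppose $\mu_p\subset F$, and trivialize all Tate twists by a fixed root of unity in $F$. Put $A=T(F)[p]$ and $\Lambda=H^*(A)$. Chern classes make $\Lambda$ a free $R$-module, so it embeds in $\Lambda_\loc$. For a finite set $\Sigma$ of points of $\Div^1$ over an algebraically closed field, let $\Gr_\Sigma$ be the product of the $B_\dR^+$-Grassmannians of $G_\der$ at these points. A class $f\in H^*(\Gr_\Sigma/A)$ restricts to a function $Q^\Sigma\to\Lambda$, and thus to a linear map $R_\loc[Q]^{\otimes\Sigma}\to\Lambda_\loc$.

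\begin{lemma}\label{lemma_Gr}
This construction gives isomorphisms of graded modules
\[
H^*(\Gr_\Sigma/A)\overset\sim\longrightarrow\Hom_R(\mathsf H^{\otimes\Sigma},\Lambda)\overset\sim\longrightarrow\Hom_R(R[y_1,\dots,y_r]^{\otimes\Sigma},\Lambda).
\]
The reduction modulo $\Lambda^{>0}$ is $H^*(\Gr_\Sigma)$, and it is identified with $H^*((\Omega K)^\Sigma)$ as a ring. In degrees $\le2n$ nothing changes if $\Gr_\Sigma$ is replaced by a closed union of Iwahori orbits containing all those of dimension $\le n$.
\end{lemma}

\begin{proof}
Bott--Samelson varieties exist in this setting as well \cite[\S VI.5]{FS}. For an orbit $w$ in $\Gr_\Sigma$ of dimension $n$, let $Z_w$ be the product of those for its factors. It is an $n$-fold iterated $\mathbb P^1$-bundle with sections, and the sections define a boundary $\partial Z_w$. By Lemma \ref{lemma_Line}, there is an integration map $\int_w\colon H^*(Z_w/A)\to\Lambda[-2n]$, and it is an isomorphism on the cohomology relative to $\partial Z_w$. For $\mathbb P^1$ with $A$ acting through a root $\alpha$, the integral is the difference of the values at the two fixed points, divided by $\alpha$. Applying this $n$ times shows that $\int_wf$ is the value of $f$ on the element \eqref{eq_BS}.

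The proper map from $Z_w$ to the closure of the orbit is an isomorphism over the orbit, whose complement has preimage $\partial Z_w$. So $\Gr_\Sigma$ is obtained, as a v-sheaf, by successively attaching the $Z_w$ along their boundaries. By induction, the $\int_w$ identify $H^*(\Gr_\Sigma/A)$ with $\prod_w\Lambda[-2\dim w]$, and likewise without $A$. This gives the first isomorphism, the reduction and the last claim.

The same description holds over $\bC$. In both cases restriction to $Q^\Sigma$ is an injective ring homomorphism, so the rings agree. Finally, the second map is a map of free graded $\Lambda$-modules which are bounded below, and it is an isomorphism modulo $\Lambda^{>0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_C}}

\subsubsection*{Step 1}
Let $G_{\mathrm{ab}}=G/G_\der$ and choose a section $G_{\mathrm{ab}}\to T$. Put $B_0=\Bun_{G_{\mathrm{ab}}}^\kappa=*/G_{\mathrm{ab}}(F)$. The universal bundle induces a $T$-bundle $\EE_0$ over $B_0$. Let $\GG\to B_0$ classify $G$-bundles with a meromorphic isomorphism to $\EE_0\times^TG$ which is regular and invertible after projection to $G_{\mathrm{ab}}$.

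Every $G$-bundle is v-locally trivial away from $\infty$ \cite[III.3.1]{FS}, and $G(\KK)\to G_{\mathrm{ab}}(\KK)$ is surjective. So $\GG\to\Bun_G^\kappa$ is v-locally a product with fiber $G_\der(\KK)$. By Proposition \ref{prop_Acyclic},
\[
H^*(\Bun_G^\kappa)=H^*(\GG).
\]

\subsubsection*{Step 2}
Put $\mathsf D=\coprod_n(\Div^1)^n$. Cover $\GG$ by the subspace of $\GG\times\mathsf D$ where the meromorphic isomorphism is an isomorphism away from the given points. The \v Cech nerve $\GG_\bullet$ of this cover maps to $S_\bullet=B_0\times\mathsf D^{\bullet+1}$. A geometric point of $S_j$ gives $j+1$ finite sets of points. If $\Sigma$ is their intersection, the fiber of $\GG_j$ is $\Gr_\Sigma$.

Over each component of $S_j$, the space $\GG_j$ is closed in a Beilinson--Drinfeld Grassmannian. So it is a countable increasing union of closed subspaces which are proper over $S_j$, with products of Schubert varieties as fibers \cite[\S VI.2]{FS}. By the last claim of Lemma \ref{lemma_Gr}, their cohomology stabilizes uniformly in each degree. Hence (C2) applies to $\GG_j\to S_j$.

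Let $\BB^b$ be the $b$-th direct image of $\Fp$ along $\GG_\bullet\to S_\bullet$. We have the Leray spectral sequence
\begin{equation}\label{eq_Leray}
E_2^{a,b}=H^a(S_\bullet,\BB^b)\Longrightarrow H^{a+b}(\GG).
\end{equation}

For $\bk\in\mathbb N^r$ put $|\bk|=\sum m_ik_i$ and $\Div^\bk=\prod\Div^{k_i}$. Let $\bL_\bk$ be the exterior product of the local systems $\Fp(-m_i)^{(k_i)}$. Cover $B_0\times\Div^\bk$ in the same way, by requiring the divisors to be supported on the given points. The \v Cech nerve is proper over $S_\bullet$ with finite fibers, so $\bL_\bk$ has no higher direct images. Its direct image $\DD_\bk$ thus satisfies
\[
H^a(S_\bullet,\DD_\bk)=H^a(B_0\times\Div^\bk,\bL_\bk).
\]
Proposition \ref{prop_Div}, with $u=t^{2m_i}$, gives
\[
\sum_{a,\bk}\dim H^a(S_\bullet,\DD_\bk)\,t^{a+2|\bk|}=\AB_G.
\]
It therefore suffices to show that $\BB^b\cong\bigoplus_{2|\bk|=b}\DD_\bk$ and that \eqref{eq_Leray} degenerates.

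\subsubsection*{Step 3}
Suppose $\mu_p\subset F$. The group $A$ acts on $\EE_0$, and so on $\GG_\bullet$ over $S_\bullet$. It acts trivially on the subspace $\GG_{T,\bullet}$ of modifications of $\EE_0$ by $Q$-valued divisors. Let $\BB^b_A$ and $\BB^b_{T,A}$ be the direct images of $\Fp$ from $\GG_\bullet/A$ and from $\GG_{T,\bullet}/A$.

The space $\GG_{T,j}$ is an increasing union of closed subspaces with finite fibers over $S_j$. So it has no higher direct images, and a section $f$ of $\BB^b_{T,A}$ is a locally constant $\Lambda^b$-valued function on $Q$-valued divisors supported in $\Sigma$. Extend $f$ linearly to the group ring of such divisors. For a point $x$ put $y_i[x]=\sum_\lambda c_{i,\lambda}e^{\lambda x}$. For divisors $D_i=x_{i,1}+\dots+x_{i,k_i}$ supported in $\Sigma$, define
\[
\Theta_\bk(f)(D_1,\dots,D_r)=f\Bigl(\prod_{i,l}y_i[x_{i,l}]\Bigr)\in\Lambda_\loc^{b-2|\bk|}.
\]
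This is a finite sum of locally constant functions of the $x_{i,l}$, with denominators bounded in terms of $\bk$. It is symmetric, so it descends to the divisors. We obtain maps of sheaves on $S_\bullet$,
\[
\BB^b_A\longrightarrow\BB^b_{T,A}\overset{\Theta_\bk}\longrightarrow\Lambda_\loc^{b-2|\bk|}\otimes\DD_\bk.
\]
At a geometric point, tuples of divisors supported in $\Sigma$ correspond to the monomials of $R[y_1,\dots,y_r]^{\otimes\Sigma}$, and these composites are the map of Lemma \ref{lemma_Gr}. By (C2), they define an isomorphism
\begin{equation}\label{eq_Iso}
\BB^b_A\overset\sim\longrightarrow\bigoplus_\bk\Lambda^{b-2|\bk|}\otimes\DD_\bk.
\end{equation}
Reducing modulo $\Lambda^{>0}$ gives the required description of $\BB^b$. It also shows that $\BB^b_A\to\BB^b$ is split surjective.

\subsubsection*{Step 4}
Consider the Leray spectral sequences of $\GG_\bullet/A$ and $\GG_{T,\bullet}/A$ over $S_\bullet$. The second degenerates, because the action is trivial and $\GG_{T,\bullet}$ has no higher direct images. The restriction map between the $E_2$-pages is injective. Indeed, by \eqref{eq_Iso}, its composite with the $\Theta_\bk$ is the inclusion
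\[
\bigoplus_\bk\Lambda\otimes H^*(S_\bullet,\DD_\bk)\subseteq\prod_\bk\Lambda_\loc\otimes H^*(S_\bullet,\DD_\bk).
\]
So the first spectral sequence degenerates. Its $E_2$-page surjects onto that of \eqref{eq_Leray}, which therefore degenerates too. This finishes the proof if $\mu_p\subset F$.

\subsubsection*{Step 5}
In general put $F'=F(\mu_p)$. Its degree $\delta$ over $F$ is prime to $p$. Define $\GG'$ like $\GG$, on the curve $X_S\otimes_FF'$ and over the same base $B_0$. Cover it using the preimages of the points in $\mathsf D$. Steps 3 and 4 apply unchanged to $\GG'_\bullet\to S_\bullet$, with $\Sigma$ replaced by its preimage. So its Leray spectral sequence degenerates, and $\BB'^b\cong\bigoplus\DD'_\bk$.

Pullback of bundles gives a map $\GG_\bullet\to\GG'_\bullet$, and pushforward of divisors gives maps $\DD_\bk\to\DD'_\bk$. We claim that the composite
\[
\bigoplus_{2|\bk|=b}\DD_\bk\longrightarrow\bigoplus_{2|\bk|=b}\DD'_\bk\cong\BB'^b\longrightarrow\BB^b
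\]
is an isomorphism. It suffices to check this at geometric points, and there one point $x\in\Sigma$ at a time.

The Grassmannians at the $\delta$ points above $x$ all equal $\Gr_x$, and $\GG\to\GG'$ is the diagonal. Modulo $R^{>0}$, a monomial $y^\bk$ is a combination of fundamental classes of dimension $|\bk|$. So evaluation on it is a map $H^{2|\bk|}(\Gr_x)\to\Fp(-|\bk|)$ which does not depend on a choice of root of unity, and its target is the fiber of $\bL_\bk$. After choosing one root of unity at $x$, the composite is therefore dual to
\[
H_*(\Omega K)\xrightarrow{\ \text{diagonal}\ }H_*(\Omega K)^{\otimes\delta}\xrightarrow{\ \text{product}\ }H_*(\Omega K).
\]
This ring homomorphism is multiplication by $\delta$ on indecomposables, so it is bijective. The claim follows. It identifies $\BB^b$, and it shows that the $E_2$-page for $\GG'$ surjects onto that of \eqref{eq_Leray}. Hence \eqref{eq_Leray} degenerates.

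\subsubsection*{Step 6}
Finally we drop the assumption on $G_\der$. Choose a central extension $\widetilde G$ of $G$ by a split torus $Z$ such that $\widetilde G_\der$ is simply connected, and a lift $\tilde\kappa$ of $\kappa$. Then $\widetilde G$ satisfies (H), and $\Bun_{\widetilde G}^{\tilde\kappa}\to\Bun_G^\kappa$ is a gerbe banded by $Z(F)$ \cite[\S III.2]{FS}. The cokernel of $X_*(Z)\to X_*(\widetilde G_{\mathrm{ab}})$ is $\pi_1(G)$, which has no $p$-torsion. So there is a map $\widetilde G\to Z$ whose restriction to $Z$ is multiplication by an integer prime to $p$. The classes pulled back along it restrict to a basis of $H^*(Z(F))$ on the fibers of the gerbe. By the Leray--Hirsch theorem, $P(Z(F))\,P(\Bun_G^\kappa)=\AB_{\widetilde G}=P(Z(F))\,\AB_G$. \qed

\section{Group cohomology computations}\label{sect_Groups}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Every point $b$ outside the semistable locus has $c_b\ge2+d\,n_G$. By Theorem \ref{thm_HN}(1), the restriction $H^i(\Bun_G^\kappa)\to H^i(G_\kappa(F))$ is an isomorphism for $i\le d\,n_G$. Now use Theorem \ref{thm_C}.
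\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Theorems \ref{thm_C} and \ref{thm_HN}(2) give
\begin{equation}\label{eq_Recursion}
\AB_G=\sum_{(MN,\kappa_M)}t^{2\langle2\rho,\nu\rangle+d\dim N}\,P(M_{\kappa_M}(F)),
\end{equation}
where the sum runs over the points of $\Bun_G^\kappa$. In particular, all the cohomology groups are finite-dimensional. The term with $M=G$ is $P(G_\kappa(F))$. As $p$ is pretty good for every Levi subgroup, \eqref{eq_Recursion} determines this term by induction on the semisimple rank.

On a Riemann surface of genus $g$ with $d=2g-2$, the stack of $G$-bundles of degree $\kappa$ has rational Poincar\'e series $\AB_G$. Its Harder--Narasimhan strata are indexed by the same set, have real codimension $2\langle2\rho,\nu\rangle+(2g-2)\dim N$, and form a perfect stratification \cite{AB}. So the Poincar\'e series of the semistable loci satisfy the same recursion. This proves (1).

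Laumon and Rapoport \cite{LR} solved this recursion. Their inversion is a formal identity and applies for every $d$, since $d$ disappears from the exponents when each series attached to a group with $n$ positive roots is divided by $t^{dn}$. For simply connected $G$ their solution is the formula in (2).
\end{proof}

\begin{example}
Suppose $\mu_p\subset F$, and put
\[
a_0=\frac{(1+t)^{d+2}}{1-t^2},\qquad a_m=\frac{(1+t^{2m+1})^{d+2}}{(1-t^{2m})(1-t^{2m+2})}\quad(m\ge1).
\]
For $p\ge5$, the split group of type $G_2$ has
\[
P(G_2(F))=a_1a_5-t^{5d}\Bigl(\frac{t^6}{1-t^6}+\frac{t^{10}}{1-t^{10}}\Bigr)a_0a_1+\frac{t^{6d+8}}{(1-t^4)^2}\,a_0^2.
\]
The series begins with $1+t^2+(d+2)t^3+2t^4+\cdots$. The class in degree $2$ is the Hilbert symbol of Moore and Matsumoto.
\end{example}

\end{document}
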